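\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\title[Positive Currents without Integrability]{Level Sets of Positive Currents without Integrability and the Singular Set of Pseudoholomorphic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

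\begin{document}

\begin{abstract}
By Siu's theorem, the points where a closed positive current on a complex manifold has density at least $c$ form an analytic set. The proof rests on holomorphic functions, and a nonintegrable almost complex structure generally has none.

We show that the top dimensional part of such a level set, and the sharp size of the rest, can be recovered from positivity and Stokes' theorem. For a closed positive current of any bidimension $(p,p)$ on a smooth almost complex manifold, each level set is the union of a $J$-holomorphic cycle of dimension $2p$ and a rectifiable set of locally finite $(2p-2)$-dimensional Minkowski content. Siu's decomposition of the current also holds.

As an application we prove the conjecture of Rivi\`ere and Tian on weakly pseudoholomorphic maps, in all dimensions and for every compact symplectic target with a compatible almost complex structure. The singular set has locally finite measure in codimension four, and up to codimension six it is itself a $J$-holomorphic cycle.
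\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M^{2n},J)$ be a smooth almost complex manifold with a Hermitian metric $g$, and put $\omega=g(J\cdot,\cdot)$. A current $T$ is \emph{positive of bidimension $(p,p)$} if
\begin{align}\label{e:positive}
T(\Psi)=\int \Psi_x(P)\,d\sigma(x,P)
\end{align}
for a Radon measure $\sigma$ on the bundle of complex $p$-planes $P\subseteq T_xM$. Here $P$ is identified with its unit $2p$-vector, and the mass measure $\|T\|$ is the projection of $\sigma$ to $M$. If $T$ is also closed, its density and level sets
\begin{align}
\nu_T(x)=\lim_{r\to0}\frac{\|T\|(B_r(x))}{\bv_{2p}\,r^{2p}}\,,\qquad E_c(T)=\{\nu_T\geq c\}
\end{align}
are well defined, where $\bv_k$ is the volume of the unit ball in $\R^k$. When $J$ is integrable, Siu \cite{Siu} proved that $E_c(T)$ is analytic for every $c>0$, and that $T$ splits into analytic cycles and a diffuse closed remainder. This contains King's theorem \cite{King} that closed positive integer rectifiable currents are analytic cycles. See \cite{DNN} for a recent extension to pluriharmonic currents.

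Without integrability, much of what is known concerns integer multiplicity. Edelen, Naber and Valtorta \cite{ENV} showed that Reifenberg flat sets whose approximating planes are uniformly positive for an almost calibration, such as a power of $\omega$, are rectifiable with volume bounds. Sets with holes are treated in \cite{BPV}. No Dini condition is needed there, since the volume is controlled by Stokes' theorem. For finer structure, \cite{ENV} turns to King's theorem and hence to an integrable $J$. For smooth $J$, the regularity theory of \cite{RT09,Spo} bounds the dimension of the singular set of an integral cycle. General positive currents have been studied through their tangent cones \cite{Bel} and through pluripotential theory \cite{Elk}, but we know of no structure theorem for their level sets when $p\geq2$.

Such currents cannot be avoided. The energy of a pseudoholomorphic map is a diffuse closed positive current, and the singular set of the map is one of its level sets. In this paper we apply the principle of \cite{ENV}, that positivity turns Stokes' theorem into a volume bound, to a self-intersection of $T$. To state the result we need two notions.

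\begin{definition}[Complex $k$-Sets and $J$-Holomorphic Cycles]
A closed set $E\subseteq M$ is a \emph{complex $k$-set} if
\begin{enumerate}
\item each compact $K$ has a constant $C$ with $\Vol\big(B_r(E\cap K)\big)\leq Cr^{2n-2k}$ for all small $r$,
\item $E$ is countably $2k$-rectifiable, and its tangent planes are complex $\cH^{2k}$-almost everywhere.
\end{enumerate}
We write $[E]$ for the current of integration over $E$, with multiplicity one and the complex orientation. A \emph{$J$-holomorphic cycle} is a closed positive integer rectifiable current.
\end{definition}

\begin{remark}
A complex $k$-set has locally finite $\cH^{2k}$ measure, and a complex $0$-set is discrete.
\end{remark}

\begin{theorem}[Structure of Level Sets]\label{t:main}
Let $T$ be a closed positive current of bidimension $(p,p)$, $p\geq1$, on a smooth almost complex manifold. Then:
\begin{enumerate}
\item For each $c>0$, the set $E_c(T)$ is a complex $p$-set and $[E_c(T)]$ is a $J$-holomorphic cycle. Moreover
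\begin{align}
E_c(T)=\spt\,[E_c(T)]\ \cup\ \Sigma_c\,,
\end{align}
where $\Sigma_c$ is a complex $(p-1)$-set.
\item There are numbers $\lambda_j>0$ and $J$-holomorphic cycles $V_j$ such that
\begin{align}
T=\sum_j\lambda_jV_j+T_0\,,
\end{align}
where $T_0=T\res\{\nu_T=0\}$ is closed. For each $c>0$ the family $\{\spt V_j:\lambda_j\geq c\}$ is locally finite.
\end{enumerate}
\end{theorem}

\begin{remark}
The dimension of $\Sigma_c$ is sharp already in $\C^n$. We do not prove that $\Sigma_c$ is in turn a union of $J$-holomorphic cycles of lower dimensions, which would be the complete analogue of Siu's theorem.
\end{remark}

\begin{remark}
Continuity of $J$, which suffices in \cite{ENV}, is not enough here. Let $h:\C\to\C$ be smooth and vanish exactly on a closed set $Z$, with $dh=0$ on $Z$. Choose a continuous matrix function $B$ on $\C^2$ that equals $0$ on the graph of $0$ and $dh$ on the graph of $h$. Conjugating the standard structure by $(v,w)\mapsto(v,w+Bv)$ makes both graphs $J$-holomorphic. Their sum has density two on the arbitrary closed set $Z\times\{0\}$.
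\end{remark}

In outline, we average $T$ against a Fubini--Study form centered on the diagonal and obtain closed $2$-forms which regularize its density. These forms are not of type $(1,1)$, but they tame $J$. Taming survives the averaging, and also the symplectic reduction which removes the part of $T$ of small density. Intersecting $T$ with the reduced forms gives uniformly positive cycles of dimension $2p-2$. We bound their mass by Stokes' theorem and a maximum principle, and a Jensen formula shows that their limit has definite density on $\Sigma_c$.

For integrable $J$ the ingredients are classical: the potential of Skoda \cite{Sko}, the Legendre transform of Kiselman \cite{Kis}, and the regularization and self-intersection method of Demailly \cite{Dem}. Our use of the maximum principle is modeled on White's area blow-up sets \cite{Whi}. The new points are that this scheme can be run with tame forms, and that the error caused by nonintegrability is only the square root of the potential.

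\subsection{Examples and Applications}

\subsubsection{Weakly Pseudoholomorphic Maps}

Let $n\geq2$, and let $(X,\omega_X)$ be a closed symplectic manifold with a smooth compatible almost complex structure $J_X$. We call $u\in W^{1,2}_{loc}(M,X)$ \emph{admissible} if
\begin{align}
du\circ J=J_X\circ du\ \text{ a.e.},\qquad d(u^*\omega_X)=0\ \text{ as distributions}.
\end{align}
This includes the locally approximable $J$-holomorphic maps of Rivi\`ere and Tian \cite{RT04}. Let $\Sing u$ be the complement of the largest open set on which $u$ is smooth. By $\epsilon$-regularity $\cH^{2n-2}(\Sing u)=0$, see \cite{RT04,Wang}. Rivi\`ere and Tian proved that $\Sing u$ is discrete when $n=2$ and $X$ is projective algebraic. Their work led to the conjecture that $\cH^{2n-4}(\Sing u)$ is locally finite in general, see the discussion in \cite{CR}. For projective algebraic targets, uniqueness of tangent maps was proved in \cite{CR}, and Caniato \cite{Can} recently obtained a sharp partial regularity theorem. We need no assumption on $X$.

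\begin{theorem}[Singular Set of Pseudoholomorphic Maps]\label{t:maps}
If $u$ is admissible then $\Sing u$ is a complex $(n-2)$-set. In particular,
\begin{align}
\cH^{2n-4}(\Sing u\cap K)<\infty\quad\text{for every compact }K\subseteq M\,.
\end{align}
If $n\geq3$, then $[\Sing u]$ is a $J$-holomorphic cycle, and $\Sing u$ is the union of its support and a complex $(n-3)$-set.
\end{theorem}

\begin{remark}
The maps $[z_1:h(z_2)]$ into $\C P^1$, with $h$ holomorphic and $|h|\leq1$, have locally uniformly bounded energy and are singular where $z_1=h=0$. Thus the dimension is sharp, and the measure cannot be bounded in terms of the energy.
\end{remark}

\subsubsection{Bubbling}

The class of admissible maps is compact, and energy is lost only along cycles.

\begin{corollary}[Compactness]\label{c:bubbling}
Let $u_i$ be admissible maps with locally bounded energy. A subsequence converges weakly to an admissible map $u$, and
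\begin{align}
u_i^*\omega_X\to u^*\omega_X+\sum_j\lambda_jV_j
\end{align}
as currents, for a locally finite family of $J$-holomorphic cycles $V_j$ of dimension $2n-2$ and numbers $\lambda_j>0$. The convergence is smooth outside $\Sing u\cup\bigcup_j\spt V_j$.
\end{corollary}

\subsubsection{Almost Complex Submanifolds}

Level sets meet submanifolds in the way that analytic sets do.

\begin{corollary}[Restriction to Submanifolds]\label{c:sub}
Let $T$ be as in Theorem \ref{t:main}, and let $Y\subseteq M$ be a connected, properly embedded almost complex submanifold of complex dimension $q\geq1$. For each $c>0$, either $Y\subseteq E_c(T)$ or $Y\cap E_c(T)$ is a complex $(q-1)$-set.
\end{corollary}

\section{Proof of Theorem \ref{t:main}}

The statements are local, and we work in a chart. Constants $C$ are locally uniform and do not depend on the scale or on the index of a sequence. We write $d^cf=-df\circ J$ and $(S\res\Xi)(\Psi)=S(\Xi\wedge\Psi)$, and $\omega_0$ is the standard form on $\C^n$. If $P$ is a complex $q$-plane with unitary basis $e_1,\dots,e_q$, we set
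\begin{align}
\tr_P\Xi=\sum_j\Xi(e_j,Je_j)\,,\qquad \Delta_P\chi=\sum_j \big(D^2\chi(e_j,e_j)+D^2\chi(Je_j,Je_j)\big)
\end{align}
for a $2$-form $\Xi$ and a function $\chi$. Then $(\Xi\wedge\omega^{q-1})(P)=(q-1)!\tr_P\Xi$.

\subsection{Tame Forms and Uniformly Positive Cycles}

\begin{definition}
A real $2$-form $\Xi$ on a complex vector space is \emph{uniformly tame} if for all $V,W$
\begin{align}\label{e:tame}
\Xi(V,JV)\geq0\,,\qquad |\Xi(V,W)|^2\leq16\,\Xi(V,JV)\,\Xi(W,JW)\,.
\end{align}
\end{definition}

By Cauchy--Schwarz this class is closed under sums and under integration against positive measures. On a complex plane $P$, the norm of such a form is at most $C\tr_P\Xi$.

\begin{lemma}[Reduction]\label{l:reduction}
Let $\Xi$ be uniformly tame, and let $Y$ be a complex $p$-plane with $\Xi(V,JV)>0$ for all nonzero $V\in Y$. Let $\tilde V$ be the unique vector in $V+Y$ which is $\Xi$-orthogonal to $Y$. Then the forms $\Xi_Y(V,W)=\Xi(\tilde V,\tilde W)$ and $\Xi^{p+1}(V,W,Y)$ are uniformly tame.
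\end{lemma}

\begin{proof}
Every form on the segment from $\Xi|_Y$ to a positive Hermitian form is nondegenerate. So $\tilde V$ is well defined and $\Xi^p(Y)>0$. Since $J\tilde V-\widetilde{JV}\in Y$, we have $\Xi_Y(V,JV)=\Xi(\tilde V,J\tilde V)$, and $\Xi_Y$ inherits \eqref{e:tame}. Finally $\Xi^{p+1}(V,W,Y)=(p+1)\,\Xi^p(Y)\,\Xi_Y(V,W)$.
\end{proof}

Recall that the strongly positive $(k,k)$-forms at a point are the sums of pullbacks of the volume form of $\C^k$ by complex linear maps.

\begin{definition}
A closed $2k$-current $R$ of locally finite mass is a \emph{uniformly positive cycle} if it is nonnegative on strongly positive forms and $\|R\|\leq C\mu_R$, where $\mu_R=R\res\omega^k/k!$.
\end{definition}

Closed positive currents are examples, with $\mu_R=\|R\|$. In general $R$ need not be of pure type.

\begin{lemma}[Monotonicity]\label{l:mono}
Let $R$ be a uniformly positive cycle of dimension $2k$. Then:
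\begin{enumerate}
\item The limit $\nu_R(x)=\lim_{r\to0}\mu_R(B_r(x))/\bv_{2k}r^{2k}$ exists. For $r\leq r'$ small, the ratio at $r$ is at most $1+Cr'$ times the ratio at $r'$.
\item If $R$ is positive and represented by $\sigma$, and $k\geq 1$, then locally uniformly in $x$
\begin{align}\label{e:defect}
\int_{|y-x|<r_0}\frac{\dist(y-x,P)^2}{|y-x|^{2k+2}}\,d\sigma(y,P)\leq C\,.
\end{align}
\item For $c>0$, the set $E=\{\nu_R\geq c\}$ is a complex $k$-set, and $R\res E=\nu_R[E]$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=0$ then $R$ is a measure and all is clear. Let $k\geq1$. Take linear coordinates $z$ centered at $x$ in which $J$ and $g$ are standard at $x$, and let $d^c_0$ refer to the constant structure. Put $m(r)=(R\res\omega_0^k)(\{|z|<r\})$. For almost all $r<r'$, Stokes' theorem gives
\begin{align}\label{e:jensen0}
\frac{m(r')}{r'^{2k}}-\frac{m(r)}{r^{2k}}=2^{-k}\big(R\res(dd^c_0\log|z|)^k\big)(\{r<|z|<r'\})\,.
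\end{align}
The form on the right is strongly positive for the constant structure. It therefore lies within $C|z|^{1-2k}$ of a form which is strongly positive for $J$. Also $R\res\omega_0^k=k!(1+O(|z|))\mu_R$. Hence $d(r^{-2k}m)\geq-Cr^{1-2k}dm$, and $e^{Cr}r^{-2k}m(r)$ is nondecreasing for small $r$. This proves (1). On a $J$-complex plane $P$, the same form equals a positive constant times $\dist(z,P)^2|z|^{-2k-2}$, up to $O(|z|^{1-2k})$. This proves (2).

By (1), $E$ is closed and $\mu_R(B_r(x))\geq C^{-1}cr^{2k}$ for $x\in E$. This gives the Minkowski bound, and shows that $\cH^{2k}\res E$ and $\|R\|\res E$ are locally comparable. The mass of a normal $2k$-current vanishes on sets of zero integral geometric measure, so $E$ is rectifiable by the Besicovitch--Federer theorem. The restriction of such a current to a $2k$-dimensional $C^1$ submanifold is tangent to it. See \cite[3.3.13, 4.1.15--4.1.20]{Fed} for these facts. So $R\res E$ is oriented by tangent planes $\Pi$ on which every strongly positive form is nonnegative.

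Write $\Pi=(\Pi\cap J\Pi)\oplus\Pi'$. Any complex linear map on the first summand and any real linear map on $\Pi'$ extend together to a complex linear map. If $\Pi'\neq0$, we could thus find a complex linear map to $\C^k$ with negative determinant on $\Pi$. So $\Pi$ is complex and positively oriented. The multiplicity is then $\nu_R$, by differentiation of measures.
\end{proof}

\subsection{The Family of Regularizations}\label{ss:reg}

Fix a closed positive current $T$ of bidimension $(p,p)$, $p\geq1$. We treat the scale as a complex variable $t=e^{\tau+i\theta}$, so that $J\partial_\tau=\partial_\theta$.

\begin{proposition}[Tame Regularization]\label{p:reg}
Let $o\in M$ and $b>0$. There are a coordinate ball $U\ni o$, a smooth function $\nu(x,\tau)$ on $U\times(-\infty,0]$, and a smooth family of $1$-forms $\gamma(\cdot,\tau)$ on $U$ with the following properties.
\begin{enumerate}
\item $\Theta=d(\gamma+\nu\,d\theta)$ is uniformly tame on $U\times\{0<|t|\leq1\}$.
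\item $\nu$ is bounded and nondecreasing in $\tau$, with $\nu(x,0)>b$ and $\nu(x,\tau)\to\nu_T(x)$ as $\tau\to-\infty$. Also $|d_x\nu|\leq Ce^{-\tau}$.
\item The potential $\psi(x,\tau)=\int_0^\tau\nu(x,s)\,ds\leq0$ satisfies
\begin{align}\label{e:sqrt}
|\gamma-d^c_x\psi|\leq C(1+|\psi|)^{1/2}\,.
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates along the diagonal.} Take a small coordinate ball $U_0$ around $o$, with $g$ Euclidean at $o$. Choose unitary maps $L(x):T_xM\to\C^n$ depending smoothly on $x$. In the coordinate $w=L(x)(y-x)$ we have $J=i+B_x(w)+O(|w|^2)$, where $B_x(w)$ is real linear in $w$ and anticommutes with $i$. Hence $B_x(w)w=Q_1(w)+Q_2(w)$, with $Q_1$ of bidegree $(1,1)$ and $Q_2$ of bidegree $(0,2)$. Define
\begin{align}
\Phi(x,y)=w+\frac{Q_1(w)}{2i}+\frac{Q_2(w)}{4i}\,.
\end{align}
From now on we write $z=\Phi(x,y)$, so $|z|$ is comparable to $|x-y|$. On the diagonal, $d\Phi$ is complex linear for the product structure. Therefore
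\begin{align}\label{e:Phi1}
|d\Phi(JV)-i\,d\Phi(V)|\leq C|z||V|\qquad\text{for }V\in T(U_0\times U_0)\,.
\end{align}
The quadratic term $Q=\Phi-w$ satisfies $dQ(iw)-i\,dQ(w)=-Q_1-Q_2$. So for the vector $V=y-x\in T_yM$, the left side of \eqref{e:Phi1} is $O(|z|^3)$. Define $\xi\in T_yM$ by $d\Phi(\xi)=z$. Then $\xi=y-x+O(|z|^2)$, and \eqref{e:Phi1} gives
\begin{align}\label{e:Phi2}
d\Phi(J\xi)=iz+O(|z|^3)\,.
\end{align}

\emph{Step 2: the tame form.} On $\C^{n+1}\setminus\{0\}$ put
\begin{align}
N=|z|^2+|t|^2\,,\qquad\alpha_0=\tfrac12d^c\log N\,,\qquad\varpi=d\alpha_0\,.
\end{align}
Then $\varpi(V,W)=2N^{-1}\langle iV^\perp,W^\perp\rangle$, where $\perp$ is the projection orthogonal to the complex line through $(z,t)$. Let $\omega_1=d\lambda$ be the constant form equal to $\omega$ at $o$. We may assume $\omega_1(v,Jv)\geq|v|^2/2$ on $U_0$. With $F(x,y,t)=(\Phi(x,y),t)$ and a large constant $A$, set
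\begin{align}
\alpha=F^*\alpha_0+A\big(\lambda(x)+\lambda(y)\big)\,,\qquad\Omega=d\alpha\,.
\end{align}
For a tangent vector $V$, let $V'$ be its $(x,y)$ component and let $\|V\|^2=2N^{-1}|(dF\,V)^\perp|^2$. By \eqref{e:Phi1} we have $F^*\varpi(V,JV)\geq\|V\|^2-C\|V\||V'|$. For $A$ large it follows that
\begin{align}
\Omega(V,JV)\geq\tfrac14\big(\|V\|^2+A|V'|^2\big)\,,\qquad|\Omega(V,W)|\leq\|V\|\|W\|+A|V'||W'|\,.
\end{align}
So $\Omega$ is uniformly tame, and strictly positive in the $y$ directions.

For a form $\Xi$ in $(x,y,t)$ with compact support in $y$, define a form in $(x,t)$ by
\begin{align}
T_*\Xi(V_1,\dots,V_j)=\int\Xi(V_1,\dots,V_j,P)\,d\sigma(y,P)\,.
\end{align}
Since $T$ is closed, $T_*$ commutes with $d$. Choose $0\leq\zeta\leq 1$ in $C_c^\infty(U_0)$, equal to $1$ near the closure of a smaller ball $U\ni o$. On $U\times\{0<|t|\leq1\}$ put
\begin{align}
\Gamma&=(2\pi)^{-p}\,T_*\big(\zeta(y)\,\alpha\wedge\Omega^p\big)+A'\big(\lambda+|t|^2d\theta\big)\,,\notag\\
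\Theta&=d\Gamma=(2\pi)^{-p}\,T_*\big(\zeta\,\Omega^{p+1}\big)+\Theta_1\,,\label{e:Theta}
\end{align}
where
\[
\Theta_1=(2\pi)^{-p}T_*(d\zeta\wedge\alpha\wedge\Omega^p)+A'\big(\omega_1+d|t|^2\wedge d\theta\big)\,.
\]
The first term of $\Theta$ is uniformly tame by Lemma \ref{l:reduction}. Since $N$ is bounded below on $\spt d\zeta$, the form $\Theta_1$ is bounded and smooth across $t=0$. It is uniformly tame once $A'$ is large. Hence $\Theta$ is uniformly tame.

The coefficients of $\Gamma$ do not depend on $\theta$. After subtracting $d\int_0^\tau\Gamma(\partial_\tau)$, we may write $\Gamma=\gamma+\nu\,d\theta$ with $\gamma(\cdot,0)$ bounded. This proves (1). For $v\in T_xM$ we record
\begin{align}\label{e:components}
\Theta(\partial_\tau,\partial_\theta)=\partial_\tau\nu\,,\qquad\Theta(\partial_\theta,v)=-d\nu(v)\,,\qquad\Theta(\partial_\tau,v)=\partial_\tau\gamma(v)\,.
\end{align}
In particular $\partial_\tau\nu\geq0$. Enlarging $A'$ gives $\nu(x,0)>b$.

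\emph{Step 3: the density.} The bound $\|T\|(B_r)\leq Cr^{2p}$ gives
\begin{align}\label{e:kernel}
\int\zeta N^{-p-a}\,d\sigma\leq C(a)|t|^{-2a}\qquad\text{for }a>0\,.
\end{align}
We have $\alpha_0(\partial_\theta)=|t|^2/N$, so $\iota_{\partial_\theta}\varpi=-d(|t|^2/N)$. As $\varpi$ is of type $(1,1)$, in the $z$ directions
\begin{align}\label{e:contract}
\iota_{\partial_\theta}\varpi=-2|t|^2N^{-2}\,\iota_{iz}\omega_0\,,\qquad\iota_{\partial_\tau}\varpi=-2|t|^2N^{-2}\,\iota_z\omega_0\,.
\end{align}
Also $|\alpha_0|\leq CN^{-1/2}$ and $|\varpi|\leq CN^{-1}$. Now expand the $(x,y)$ components of $\iota_{\partial_\theta}(\alpha\wedge\Omega^p)$, $\iota_{\partial_\theta}\Omega^{p+1}$ and $\iota_{\partial_\tau}\Omega^{p+1}$. Every term containing $\lambda$ or $\omega_1$ is $O(|t|^2N^{-p-1/2})$, and so contributes $O(|t|)$ by \eqref{e:kernel}. The contractions of $\Theta_1$ with $\partial_\theta$ and $\partial_\tau$ are $O(|t|)$ as well. Up to such errors we may replace $\alpha$ and $\Omega$ by $F^*\alpha_0$ and $F^*\varpi$.

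We have $\alpha_0\wedge\varpi^p=\tfrac12N^{-p-1}d^cN\wedge(\tfrac12dd^cN)^p$. In the $z$ directions this gives
\[
\iota_{\partial_\theta}(\alpha_0\wedge\varpi^p)=2^p|t|^2N^{-p-1}\omega_0^p\,.
\]
Since $\Phi^*\omega_0^p(P)=p!+O(|z|)$ and $\bv_{2p}=\pi^p/p!$, we get
\begin{align}\label{e:nu}
\nu=\frac1{\bv_{2p}}\int\zeta\,\frac{|t|^2}{N^{p+1}}\,d\sigma+O(|t|)\,,\qquad
|\psi|=\frac1{2p\,\bv_{2p}}\int\frac{\zeta}{N^{p}}\,d\sigma+O(1)\,.
\end{align}
The second formula is the integral of the first. Thus $\nu$ is bounded. It tends to $\nu_T(x)$, because $|z|/\dist(x,y)\to1$ as $y\to x$ and $\int_0^\infty(1+r^2)^{-p-1}d(r^{2p})=1$.

In the $z$ directions, $\varpi-2N^{-1}\omega_0$ is a multiple of $\iota_z\omega_0\wedge\iota_{iz}\omega_0$. So \eqref{e:contract} gives
\begin{align}\label{e:contract2}
\iota_{\partial_\theta}\varpi^{p+1}=-\frac{2^{p+1}|t|^2}{N^{p+2}}\,\iota_{iz}\omega_0^{p+1}\,,\qquad
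\iota_{\partial_\tau}\varpi^{p+1}=-\frac{2^{p+1}|t|^2}{N^{p+2}}\,\iota_{z}\omega_0^{p+1}\,.
\end{align}
With \eqref{e:components} and \eqref{e:kernel}, the first formula shows that $|d_x\nu|\leq C/|t|$. This proves (2).

\emph{Step 4: the error.} Let $v\in T_xM$ be a unit vector. By \eqref{e:components} and \eqref{e:contract2},
\begin{align}
\partial_\tau(\gamma-d^c_x\psi)(v)=\Theta(\partial_\tau,v)-\Theta(\partial_\theta,Jv)=-\frac2{\pi^p}\int\zeta\,\frac{|t|^2}{N^{p+2}}\,D\,d\sigma+O(|t|)\,,
\end{align}
where
\begin{align}
D=\omega_0^{p+1}\big(z,d\Phi(v),d\Phi(P)\big)-\omega_0^{p+1}\big(iz,d\Phi(Jv),d\Phi(P)\big)\,.
\end{align}
Put $\ell=\dist(y-x,P)$, and write $\xi=\xi_P+\xi'$ with $\xi_P\in P$ and $|\xi'|\leq\ell+C|z|^2$. Substitute $z=d\Phi(\xi)$ in the first term and \eqref{e:Phi2} in the second. The vectors $\xi_P$ and $J\xi_P$ lie in $P$ and drop out. As $JP=P$, we are left with
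\begin{align}
D=(\Phi^*\omega_0^{p+1})(\xi',v,P)-(\Phi^*\omega_0^{p+1})(J\xi',Jv,JP)+O(|z|^3)\,.
\end{align}
By \eqref{e:Phi1} and the invariance of $\omega_0$ under $i$, it follows that $|D|\leq C(|z|\ell+|z|^3)$. The term $|z|^3$ contributes $O(|t|)$. Integrating from $\tau$ to $0$ and applying Cauchy--Schwarz, we obtain
\begin{align}
|\gamma-d^c_x\psi|&\leq C+C\int\zeta\,\frac{|z|\,\ell}{N^{p+1}}\,d\sigma\notag\\
&\leq C+C\Big(\int\zeta\,\frac{\ell^2}{|z|^{2p+2}}\,d\sigma\Big)^{1/2}\Big(\int\frac{\zeta}{N^p}\,d\sigma\Big)^{1/2}.
\end{align}
Now \eqref{e:defect} and \eqref{e:nu} give (3).
\end{proof}

By (2), if $|x-x_0|\leq e^\tau$ then $\nu(x,s)\geq\nu_T(x_0)-Ce^{\tau-s}$ for $s\geq\tau$. Therefore
\begin{align}\label{e:pole}
-\psi(x,\tau)\geq\nu_T(x_0)|\tau|-C\qquad\text{whenever }|x-x_0|\leq e^\tau\,.
\end{align}

The limit of $\psi$ as $\tau\to-\infty$ may be infinite $\|T\|$-almost everywhere. We remove the contribution of small densities by a Legendre transform. The result has the following form.

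\begin{definition}
A \emph{potential sequence} on $U$ consists of smooth functions $0\leq f_1\leq f_2\leq\cdots$ and smooth $1$-forms $\beta_i$ such that each $d\beta_i$ is uniformly tame and
\begin{align}\label{e:potential}
|\beta_i+d^cf_i|\leq C(1+f_i)\,.
\end{align}
Its \emph{limit} is the function $f=\sup f_i$.
\end{definition}

\begin{lemma}[Attenuation]\label{l:atten}
Let $0<a<b$. There is a potential sequence on $U$ whose limit $f$ is locally bounded on $U\setminus E_a(T)$ and satisfies
\begin{align}\label{e:pole2}
f(x)\geq(\nu_T(x_0)-b)\log\frac1{|x-x_0|}-C
\end{align}
near every $x_0\in U$ with $\nu_T(x_0)>b$.
\end{lemma}

\begin{proof}
Let $\delta>0$ and $c\in[a,b]$. The function $\nu+\delta\tau$ has positive derivative in $\tau$, exceeds $b$ at $\tau=0$, and tends to $-\infty$. So it equals $c$ at a unique $\tau_c(x)<0$, which is smooth in $(x,c)$. Put
\begin{align}
\phi_c(x)=\max_{\tau\leq0}\big(c\tau-\psi(x,\tau)-\tfrac12\delta\tau^2\big)\geq0\,,\qquad\gamma_c(x)=\gamma(x,\tau_c(x))\,.
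\end{align}
The maximum is attained at $\tau_c$. Hence $\partial_c\phi_c=-|\tau_c|$ and $d\phi_c=-(d_x\psi)(x,\tau_c)$. Since $|\psi|\leq C|\tau|$, \eqref{e:sqrt} gives
\begin{align}\label{e:gammac}
|\gamma_c+d^c\phi_c|\leq C(1+|\tau_c|^{1/2})\,.
\end{align}

The form $d\gamma_c$ is the pullback of the uniformly tame form
\[
\Theta^\delta=\Theta+\delta\,d\tau\wedge d\theta=d\big(\gamma+(\nu+\delta\tau)d\theta\big)
\]
by $x\mapsto(x,\tau_c(x),0)$. The tangent vectors of this graph are $\Theta^\delta$-orthogonal to $\partial_\theta$. Adding multiples of $\partial_\theta$ makes them orthogonal to $\partial_\tau$ as well, without changing their pairings. So $d\gamma_c$ is the reduction of $\Theta^\delta$ along the complex line spanned by $\partial_\tau$ and $\partial_\theta$. It is uniformly tame by Lemma \ref{l:reduction}.

Fix a nonnegative $w\in C_c^\infty(a,b)$ with $\int w=1$. With $\delta=1/i$, define
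\begin{align}
f_i=\int w(c)\,\phi_c\,dc\,,\qquad\beta_i=\int w(c)\,\gamma_c\,dc\,.
\end{align}
The $f_i$ increase with $i$, and $d\beta_i$ is uniformly tame. The square root in \eqref{e:gammac} is what allows the next estimate. Since $w|\tau_c|^{1/2}\leq1+w^2|\tau_c|$,
\begin{align}
\int_a^b w|\tau_c|^{1/2}\,dc\leq C-\int w^2\,\partial_c\phi_c\,dc=C+2\int ww'\phi_c\,dc\leq C(1+f_i)\,.
\end{align}
This proves \eqref{e:potential}. The limit satisfies
\begin{align}
\sup_{\tau\leq0}\,(b\tau-\psi)\ \leq\ f\ \leq\ \sup_{\tau\leq0}\int_\tau^0(\nu(\cdot,s)-a)\,ds\,.
\end{align}
The lower bound and \eqref{e:pole} give \eqref{e:pole2}. If $\nu_T(x_1)<a$, then $\nu(x_1,\tau_1)<a$ for some $\tau_1$. By continuity and monotonicity, $\nu(x,s)<a$ for all $x$ near $x_1$ and $s\leq\tau_1$. So $f$ is bounded near $x_1$.
\end{proof}

\subsection{Mass Bounds for the Intersection Cycle}

In this subsection $S$ is a closed positive current of bidimension $(q,q)$, $q\geq1$, and $\sigma$ represents $S$. We intersect $S$ with the forms $d\beta_i$.

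\begin{lemma}[Integration by Parts]\label{l:parts}
For a potential sequence on $U$ there is a constant $C_1$ such that, for all $i$ and all $\chi\in C^2_c(U)$,
\begin{align}\label{e:parts}
\Big|\int\chi\,\tr_Pd\beta_i\,d\sigma+\int f_i\,\Delta_P\chi\,d\sigma\Big|\leq C_1\int(1+f_i)\big(|\nabla\chi|+|\chi|\big)\,d\sigma\,.
\end{align}
\end{lemma}

\begin{proof}
We may take $\chi$ smooth. Put $\Psi=d(\chi\,\omega^{q-1})$. As $S$ is closed, $S(\chi\,d\beta_i\wedge\omega^{q-1})=S(\beta_i\wedge\Psi)$. By \eqref{e:potential}, we may replace $\beta_i$ by $J^*df_i=-d^cf_i$ at the cost of an error of the stated size. The action of $J^*$ does not change the value of a $2q$-form on a complex $q$-plane. Hence
\begin{align}
S(J^*df_i\wedge\Psi)=-S(df_i\wedge J^*\Psi)=S(f_i\,dJ^*\Psi)\,.
\end{align}
Finally $dJ^*\Psi=-dd^c\chi\wedge\omega^{q-1}+O(|\nabla\chi|+|\chi|)$, and $\tr_Pdd^c\chi=\Delta_P\chi+O(|\nabla\chi|)$.
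\end{proof}

We have no control of $f$ near the boundary of a ball. The next lemma provides test functions which carry a bound across a small set.

\begin{lemma}[Touching]\label{l:touch}
Let $Z\subseteq U$ be nonempty and relatively closed, with $\cH^{2q}(Z)=0$. For every $\Lambda$ there are $x_0\in Z$ and a quadratic polynomial $\varphi$ such that $\varphi|_Z$ has a strict local maximum $0$ at $x_0$, and near $x_0$ we have $|\nabla\varphi|\leq2$ and $\Delta_P\varphi\geq\Lambda$ for all complex $q$-planes $P$.
\end{lemma}

\begin{proof}
Take $z_1\in Z$ and $r<1$ with $\overline B_{3r}(z_1)\subseteq U$. Consider the convex function
\[
H(y)=\max\big\{y\cdot z-|z|^2/2:\ z\in Z\cap\overline B_{3r}(z_1)\big\}\,.
\]
By Alexandrov's theorem it is twice differentiable at almost every $y\in B_r(z_1)$. There $\nabla H(y)$ is the point of $Z$ nearest to $y$, which lies in $B_{2r}(z_1)$. The map $\nabla H$ is Lipschitz on countably many sets that cover almost everything. If $D^2H$ had rank at least $2q$ on a set of positive measure, Fubini's theorem and the area formula would give $\cH^{2q}(Z)>0$. So we can fix such a point $y$ at which the rank is less than $2q$.

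Let $x_0=\nabla H(y)$, and let $\Pi$ be the orthogonal projection onto $\ker D^2H(y)$. For $x_0+w\in Z$ near $x_0$ and $h$ in this kernel, the definition of $H(y+h)$ and its second order expansion give
\begin{align}
(y-x_0)\cdot w+h\cdot w-\tfrac12|w|^2\leq o(|h|^2)\,.
\end{align}
Take $h=A\,\Pi w$. It follows that
\[
\varphi(x_0+w)=(y-x_0)\cdot w+A|\Pi w|^2-|w|^2
\]
has a strict local maximum on $Z$ at $x_0$, where $|\nabla\varphi|<1$. Every real $2q$-plane meets the kernel nontrivially. So $\Delta_P\varphi\geq A/C-C$, and we take $A$ large.
\end{proof}

\begin{proposition}[Intersection Cycle]\label{p:mass}
Let $(f_i,\beta_i)$ be a potential sequence on $U$ with limit $f$. Suppose $f$ is locally bounded outside a relatively closed set $Z_0$ with $\cH^{2q}(Z_0\cap\spt S)=0$. Then $f\in L^1_{loc}(\|S\|)$, and a subsequence of $S\res d\beta_i$ converges to a uniformly positive cycle $R$ of dimension $2q-2$. At every $x_0\in U$,
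\begin{align}\label{e:jensen}
\limsup_{\rho\to0}\ \frac1{\rho^{2q}\log(1/\rho)}\int_{B_\rho(x_0)}f\,d\|S\|\ \leq\ C(q)\,\nu_R(x_0)\,.
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: integrability.} Let $Z$ be the set of points near which $f$ is not $\|S\|$-integrable. It is relatively closed and contained in $Z_0\cap\spt S$. Suppose it is nonempty, and take $x_0$ and $\varphi$ from Lemma \ref{l:touch} with $\Lambda=3C_1+1$. For $r$ small, and then $\eta>0$ small, the compact set
\[
K=\{r/2\leq|x-x_0|\leq r,\ \varphi\geq-\eta\}
\]
is disjoint from $Z$, and $\varphi+\eta\leq1$ on $B_r(x_0)$. Let $\chi=\vartheta\,(\varphi+\eta)_+^3$, where $\vartheta\geq 0$ is a cutoff supported in $B_r(x_0)$ and equal to $1$ on $B_{r/2}(x_0)$. On the smaller ball
\begin{align}
\Delta_P\chi\geq3\Lambda(\varphi+\eta)_+^2\,,\qquad|\nabla\chi|+\chi\leq7(\varphi+\eta)_+^2\,.
\end{align}
Since $\tr_Pd\beta_i\geq0$, \eqref{e:parts} yields
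\begin{align}
\int_{B_{r/2}(x_0)}f_i\,(\varphi+\eta)_+^2\,d\|S\|\leq C+C\int_Kf\,d\|S\|<\infty\,.
\end{align}
By monotone convergence $f$ is integrable near $x_0$, a contradiction. So $Z=\emptyset$.

\emph{Step 2: the limit cycle.} The currents $R_i=S\res d\beta_i$ are closed. They are nonnegative on strongly positive forms, since on a complex plane only the $(1,1)$ part of $d\beta_i$ contributes to such a pairing. The measure $\mu_{R_i}$ is the projection of $(\tr_Pd\beta_i)\,\sigma$, so tameness gives $\|R_i\|\leq C\mu_{R_i}$. By Step 1 and \eqref{e:parts}, these measures are locally uniformly bounded. A subsequence therefore converges to a uniformly positive cycle $R$. For $\chi\geq0$ in $C^2_c(U)$, we get in the limit
\begin{align}\label{e:limitparts}
\int\chi\,d\mu_R\geq-\int f\,\Delta_P\chi\,d\sigma-C_1\int(1+f)\big(|\nabla\chi|+\chi\big)\,d\sigma\,.
\end{align}

\emph{Step 3: the Jensen formula.} Make a linear change of coordinates so that $g$ is Euclidean at $x_0$. Put $r=|x-x_0|$ and $s=r^2+\rho^2$. For a large constant $A$ and $s\leq A^{-2}$, define
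\begin{align}
G(s)=\int_s^{A^{-2}}\varsigma^{-q}\big(1+A\sqrt\varsigma\big)\,d\varsigma\,.
\end{align}
Here $A\sqrt s\leq1$, so $G''\geq0$. Regarding $G$ as a function of $x$, we have $|\nabla G|+G\leq Cs^{1/2-q}$ and
\begin{align}
\Delta_PG&\leq4q\,G'+4r^2G''+Cs^{1/2-q}\notag\\
&\leq-4\rho^2s^{-q-1}-2Ar^2s^{-q-1/2}+Cs^{1/2-q}\notag\\
&\leq-2\rho^2s^{-q-1}-(2A-C)s^{1/2-q}\,,
\end{align}
with $C$ independent of $A$. Fix $A$ so large that $(2A-C)s^{1/2-q}\geq C_1(|\nabla G|+G)$. Apply \eqref{e:limitparts} to $\chi=\vartheta G$, where $0\leq\vartheta\leq 1$ is a fixed cutoff equal to $1$ near $x_0$ and supported in a small ball $\{r<r_0\}$. The region where $\vartheta\neq1$ contributes $O(1)$ as $\rho\to0$, because $f$ is integrable. Also $\int_{r<r_0} s^{1/2-q}\,d\sigma=O(1)$ by Lemma \ref{l:mono}. Hence
\begin{align}
2^{-q}\rho^{-2q}\int_{\{r<\rho\}}f\,d\|S\|&\leq\int\vartheta G\,d\mu_R+C\notag\\
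&\leq4\int_0^{r_0}\frac{\mu_R(\{|x-x_0|<r\})\,r}{(r^2+\rho^2)^q}\,dr+C\,.
\end{align}
The right side is $\big(4\bv_{2q-2}\,\nu_R(x_0)+o(1)\big)\log(1/\rho)$. This proves \eqref{e:jensen}.
\end{proof}

\subsection{Rectifiability and Volume Control of the Level Sets}

Let $T$ and $S$ be closed positive currents of bidimensions $(p,p)$ and $(q,q)$, with $p,q\geq1$, and let $\sigma$ represent $S$. We show that $\nu_T$ is constant along $S$, and that it can jump only in codimension two.

\begin{proposition}[Constancy]\label{p:const}
For every bounded Borel function $\phi$ on $\R$, the current $\phi(\nu_T)\,S$ is closed.
\end{proposition}

\begin{proof}
Take $\nu,\gamma,\psi,\Theta$ from Proposition \ref{p:reg}, and fix a compact set $K\subseteq U$. The pairs $(-\psi(\cdot,\tau),\gamma(\cdot,\tau))$ form a potential sequence along any sequence $\tau\downarrow-\infty$, with a uniform constant. Since $|\psi|\leq C|\tau|$, Lemma \ref{l:parts} gives
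\begin{align}
\int_K\tr_P\Theta\,d\sigma\leq C(1+|\tau|)\,.
\end{align}
By \eqref{e:tame} and \eqref{e:components}, $|d\nu(v)|^2\leq16\,\partial_\tau\nu\,\tr_P\Theta$ for every unit vector $v\in P$. Therefore
\begin{align}
\Big(\int_K\big|d\nu|_P\big|\,d\sigma\Big)^2\leq C(1+|\tau|)\int_K\partial_\tau\nu\,d\sigma\,.
\end{align}
The last integral is an integrable function of $\tau$, because $\nu$ is bounded and monotone. As $1/(1+|\tau|)$ is not integrable, the right side tends to zero along some sequence $\tau_i\to-\infty$.

Let $\phi$ be smooth. The boundary of $\phi(\nu(\cdot,\tau_i))S$ is $-\phi'(\nu)\,S\res d\nu$, and its mass in $K$ tends to zero. Since $\nu(\cdot,\tau_i)\to\nu_T$ boundedly, $\phi(\nu_T)S$ is closed. The class of $\phi$ with this property is stable under bounded pointwise limits, so it contains all bounded Borel functions.
\end{proof}

\begin{proposition}[Jumps]\label{p:jump}
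Suppose $\cH^{2q}(E_a(T)\cap\spt S)=0$ for some $a>0$. Then $E_c(T)\cap E_{c'}(S)$ is a complex $(q-1)$-set for all $c>a$ and $c'>0$.
\end{proposition}

\begin{proof}
Choose $b\in(a,c)$. Apply Proposition \ref{p:mass} to the potential sequence of Lemma \ref{l:atten}, with $Z_0=E_a(T)\cap U$. At a point $x_0\in E_c(T)\cap E_{c'}(S)$, \eqref{e:pole2} shows that the left side of \eqref{e:jensen} is at least $\bv_{2q}(c-b)c'$. So this closed set is locally contained in $\{\nu_R\geq\kappa\}$ for some $\kappa>0$. We conclude by Lemma \ref{l:mono}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:mono}, $E_c(T)$ is a complex $p$-set and $T\res E_c(T)=\nu_T[E_c(T)]$. For a Borel set $I\subseteq[c,\infty)$ put
\begin{align}
V_I=\frac{1_I(\nu_T)}{\nu_T}\,T=[\{\nu_T\in I\}]\,.
\end{align}
By Proposition \ref{p:const} with $S=T$, this is a $J$-holomorphic cycle. In particular so is $[E_c(T)]$. By the same proposition $T_0$ is closed.

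The density of $V_I$ is upper semicontinuous and equal to one $\|V_I\|$-almost everywhere, so it is at least one on $\spt V_I$. Thus, if $\spt V_I$ meets a compact set $K$, then $\{\nu_T\in I\}$ carries a definite amount of $\|T\|$ in a fixed neighborhood of $K$. This can happen for only boundedly many disjoint sets $I\subseteq[c,\infty)$. Consequently, on $E_c(T)\cap K$ the function $\nu_T$ takes finitely many values outside a $\|T\|$-null set. Let $\lambda_j$ be the positive values taken on sets of positive $\|T\|$-measure, and let $V_j=V_{\{\lambda_j\}}$. This proves (2).

For (1), let $T'=T\res\{\nu_T<c\}$, which is closed and positive, and put $\Sigma_c=E_c(T')$. Outside $\spt[E_c(T)]$ we have $T=T'$, and $\nu_{T'}\leq\nu_T$ everywhere. Hence $E_c(T)=\spt[E_c(T)]\cup\Sigma_c$. By (2), each point has a neighborhood and a number $0<a<c$ such that $\nu_T<a$ holds $\|T'\|$-almost everywhere in that neighborhood. There the set $E_a(T')\subseteq E_a(T)$ is $\|T'\|$-null, and so it is $\cH^{2p}$-null by Lemma \ref{l:mono}(3). Proposition \ref{p:jump}, with both currents equal to $T'$, shows that $\Sigma_c$ is a complex $(p-1)$-set.
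\end{proof}

\section{Proofs of the Applications}

\subsection{Restriction to Submanifolds}

\begin{proof}[Proof of Corollary \ref{c:sub}]
By Proposition \ref{p:const} with $S=[Y]$ and the constancy theorem, $\nu_T$ equals a constant $\lambda$ almost everywhere on $Y$. If $\lambda\geq c$, the closed set $E_c(T)$ contains $Y$. Otherwise apply Proposition \ref{p:jump} with $\lambda<a<c$ and $c'=1$.
\end{proof}

\subsection{The Singular Set}

Let $u$ be admissible. By compatibility, $u^*\omega_X$ is a nonnegative $(1,1)$-form. So $T=u^*\omega_X$ is a closed positive current of bidimension $(n-1,n-1)$, with $\|T\|=\frac12|du|^2\,d\Vol$. We recall the $\epsilon$-regularity theorem, compare \cite{RT04,Wang}, and include its short proof because our hypotheses are slightly weaker.

\begin{lemma}\label{l:epsreg}
There is $\epsilon_0>0$ with the following property, for $r$ small locally uniformly in $x$. If $u$ is admissible and $r^{2-2n}\int_{B_r(x)}|du|^2\leq\epsilon_0$, then $u$ is smooth on $B_{r/8}(x)$, with derivative bounds independent of $u$.
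\end{lemma}

\begin{proof}
Embed $X$ isometrically in $\R^L$, and extend $J_X$ to a smooth compactly supported matrix function. By Lemma \ref{l:mono} and the Poincar\'e inequality, $J_X(u)$ has BMO norm at most $C\sqrt{\epsilon_0}$ on $B_{r/2}(x)$. Let $B_s$ be a small ball centered in $B_{r/4}(x)$, in coordinates which are standard at its center. There $du=-J_X(u)\,du\,J_0+O(s|du|)$.

Let $v\in W^{1,2}_0(B_s)$ be the difference between $u$ and its harmonic replacement, so that $\int|dv|^2=\int\langle dv,du\rangle$. As $J_0$ is antisymmetric, $\langle dv,J_X(u)\,du\,J_0\rangle$ is a sum of entries of $J_X(u)$ times Jacobians $\partial_iv^a\partial_ju^b-\partial_jv^a\partial_iu^b$. The Hardy space bound for Jacobians \cite{CLMS} and duality with BMO give $\|dv\|_2\leq C(\sqrt{\epsilon_0}+s)\|du\|_{L^2(B_s)}$. Hence for $\kappa<1$
\begin{align}
\int_{B_{\kappa s}}|du|^2\leq C\big(\kappa^{2n}+\epsilon_0+s^2\big)\int_{B_s}|du|^2\,.
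\end{align}
By iteration and Morrey's lemma, $u$ is uniformly H\"older continuous. Taking the divergence of the equation gives $\Delta_gu=Q(x,u,du)$, with $Q$ smooth and of quadratic growth in $du$. Continuous solutions of such systems are smooth, with estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:maps}]
Let $\Sigma=\Sing u$. By Lemma \ref{l:epsreg}, $\Sigma=\{\nu_T>0\}=E_\epsilon(T)$ for some $\epsilon>0$. By Lemma \ref{l:mono} this set is Lebesgue null, hence $\|T\|$-null, hence $\cH^{2n-2}$-null. So $[E_\epsilon(T)]=0$, and Theorem \ref{t:main} shows that $\Sigma$ is a complex $(n-2)$-set.

Now let $n\geq3$. We will realize $\Sigma$ locally as a level set of a closed positive current of bidimension $(n-2,n-2)$. Use the notation of Section \ref{ss:reg} with $p=n-1$, and consider the potential sequence
\[
f_i=-\psi(\cdot,-i)\,,\qquad \beta_i=\gamma(\cdot,-i)\,.
\]
Since $T$ is smooth off $\Sigma$, \eqref{e:nu} shows that its limit $f$ is locally bounded there. Proposition \ref{p:mass} with $S=T$ gives a uniformly positive cycle $R$. By \eqref{e:pole} and \eqref{e:jensen}, $\nu_R\geq\kappa>0$ on $\Sigma\cap U$.

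At $\tau=-i$, and in the $x$ directions, let
\begin{align}
\Theta^0_i=(2\pi)^{-p}\,T_*\big(\zeta F^*\varpi^n\big)=(2\pi)^{-p}2^n\,T_*\Big(\zeta\,\frac{|t|^2}{N^{n+1}}\,\Phi^*\omega_0^n\Big)\,.
\end{align}
We have $\Omega^n-F^*\varpi^n=O(N^{-p})$. So \eqref{e:Theta} and \eqref{e:nu} give $|d\beta_i-\Theta_i^0|\leq C(1+f)$. Along a subsequence, $T\res\Theta^0_i$ therefore converges to a current $R^0$ with
\begin{align}\label{e:R0}
\|R^0-R\|\leq C(1+f)\|T\|\,.
\end{align}
The current $R^0$ is closed, because $d\Theta^0_i=(2\pi)^{-p}T_*(d\zeta\wedge F^*\varpi^n)=O(|t|^2)$.

We claim that $R^0$ is positive. Up to a constant factor, $|t|^2N^{-n-1}$ is an approximate identity on $\C^n$. So off $\Sigma$, the forms $\Theta^0_i$ converge locally uniformly to a positive multiple of the nonnegative $(1,1)$-form $u^*\omega_X$. There $R^0$ is smooth and positive. On $\Sigma$, \eqref{e:R0} and Lemma \ref{l:mono}(3) give $R^0\res\Sigma=R\res\Sigma=\nu_R[\Sigma]$. This proves the claim.

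By \eqref{e:jensen} and \eqref{e:R0}, $\|R^0-R\|(B_\rho(x_0))=O(\rho^{2n-2}\log(1/\rho))$ at every point $x_0$. Hence $\nu_{R^0}=\nu_R\geq\kappa$ on $\Sigma$, while $\nu_{R^0}=0$ off $\Sigma$. That is, $\Sigma\cap U=E_\kappa(R^0)$. Theorem \ref{t:main}, applied to $R^0$, shows that $[\Sigma]$ is closed in $U$ and that the closure of $\Sigma\setminus\spt[\Sigma]$ is a complex $(n-3)$-set there. Both statements are local, which finishes the proof.
\end{proof}

\subsection{Compactness}

\begin{proof}[Proof of Corollary \ref{c:bubbling}]
Pass to a subsequence such that $u_i\to u$ weakly in $W^{1,2}_{loc}$ and almost everywhere, and such that $u_i^*\omega_X$ converges to a closed positive current $T$. The equation $du\circ J=J_X\circ du$ passes to the limit. By Lemma \ref{l:epsreg} there is $\epsilon>0$ such that the convergence is smooth outside the Lebesgue null set $E_\epsilon(T)$. There $T=u^*\omega_X$ and $\nu_T=0$.

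In Theorem \ref{t:main}(2) we thus have $T_0=u^*\omega_X$ and $\lambda_j\geq\epsilon$ for all $j$. So $u^*\omega_X$ is closed, $u$ is admissible, and the family $V_j$ is locally finite. Outside $\bigcup_j\spt V_j$ we have $\nu_T=\nu_{T_0}$, and this vanishes off $\Sing u$.
\end{proof}

\begin{thebibliography}{CLMS}

\bibitem[Bel]{Bel} C. Bellettini, \emph{Tangent cones to positive-$(1,1)$ De Rham currents}, J. Reine Angew. Math. 709 (2015).

\bibitem[BPV]{BPV} S. Bertolini, A. Preti and D. Valtorta, \emph{Calibrated Reifenberg with holes}, arXiv:2509.07731.

\bibitem[Can]{Can} R. Caniato, \emph{Sharp partial regularity of weakly pseudoholomorphic maps into projective algebraic varieties}, arXiv:2611.24815.

\bibitem[CR]{CR} R. Caniato and T. Rivi\`ere, \emph{The unique tangent cone property for weakly holomorphic maps into projective algebraic varieties}, Duke Math. J. 172 (2023).

\bibitem[CLMS]{CLMS} R. Coifman, P.-L. Lions, Y. Meyer and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. 72 (1993).

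\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DNN]{DNN} T.-C. Dinh, D.-B. Nguyen and V.-A. Nguyen, \emph{Siu's analyticity theorem for positive pluriharmonic currents}, arXiv:2606.29680.

\bibitem[ENV]{ENV} N. Edelen, A. Naber and D. Valtorta, \emph{Rectifiable Reifenberg and uniform positivity under almost calibrations}, arXiv:2405.03593.

\bibitem[Elk]{Elk} F. Elkhadhra, \emph{$J$-pluripolar subsets and currents on almost complex manifolds}, Math. Z. 264 (2010).

\bibitem[Fed]{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[Kin]{King} J. R. King, \emph{The currents defined by analytic varieties}, Acta Math. 127 (1971).

\bibitem[Kis]{Kis} C. O. Kiselman, \emph{Densit\'e des fonctions plurisousharmoniques}, Bull. Soc. Math. France 107 (1979).

\bibitem[RT04]{RT04} T. Rivi\`ere and G. Tian, \emph{The singular set of $J$-holomorphic maps into projective algebraic varieties}, J. Reine Angew. Math. 570 (2004).

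\bibitem[RT09]{RT09} T. Rivi\`ere and G. Tian, \emph{The singular set of $1$-$1$ integral currents}, Ann. of Math. 169 (2009).

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).

\bibitem[Sko]{Sko} H. Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini dans $\C^n$}, Bull. Soc. Math. France 100 (1972).

\bibitem[Spo]{Spo} L. Spolaor, \emph{Almgren's type regularity for semicalibrated currents}, Adv. Math. 350 (2019).

\bibitem[Wan]{Wang} C. Wang, \emph{Regularity and blow-up analysis for $J$-holomorphic maps}, Commun. Contemp. Math. 5 (2003).

\bibitem[Whi]{Whi} B. White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016).

\end{thebibliography}

\end{document}
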